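\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Lc}{\mathcal L}
\newcommand{\jj}{\mathbf j}
\newcommand{\ee}{\mathrm e}
\newcommand{\vt}{\vartheta}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A closed embedded Lagrangian self-shrinker in $\C^2$\\ other than the Clifford torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth closed embedded Lagrangian surface in $\C^2$ that satisfies $H+X^\perp=0$ and is not the Clifford torus. It is nonorientable, has Euler characteristic $-4$, and is invariant under a dihedral group of order $20$. It is the first member of a sequence of closed immersed Lagrangian self-shrinkers of Euler characteristic $-4k$, $k\ge1$. The surfaces are obtained by reflection from quadrilaterals with free boundary on two complex lines and two Lagrangian planes. We find these quadrilaterals by deforming a square on the Clifford torus. The main step is a radius estimate that is uniform along the deformation.
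\end{abstract}

\section{Introduction}

This paper concerns the uniqueness problem for closed embedded Lagrangian self-shrinkers in $\C^2$. A Lagrangian immersion $X:\Sigma^2\to\C^2$ is a self-shrinker if
\begin{equation}\label{eq:shrinker}
H+X^\perp=0,
\end{equation}
where $H$ is the mean curvature vector, taken as a trace. In this case $\sqrt{-2t}\,X$ moves by mean curvature. Such solutions are the models for Type~I singularities of Lagrangian mean curvature flow. The basic closed example is the Clifford torus $S^1(1)\times S^1(1)$.

Closed immersed examples were found by Anciaux \cite{Anciaux}, Lee--Wang \cite{LW2}, Castro--Lerma \cite{CL1} and Joyce--Lee--Tsui \cite{JLT}. In $\C^2$ these are tori and Klein bottles with a circle symmetry, and only the Clifford torus among them is embedded. Lee--Wang \cite{LW1} also found a noncompact embedded M\"obius band, whose stability was proved in \cite{BLZ}. Castro--Lerma \cite{CL2} and Li--Wang \cite{LiWang} characterized the Clifford torus by curvature conditions, and Chen--Ma \cite{ChenMa} proved a compactness theorem under an area bound.

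More recently, Gao--Luo--Ma--Yin \cite{GLMY} showed that compact solutions with Legendrian capillary boundary in a ball are disks or Anciaux products. Luo--Ma--Yin \cite{LMY} proved that the Clifford torus is the only embedded minimal Lagrangian torus in $\C P^2$. Lee--Yeon \cite{LY} proved the Lagrangian Willmore conjecture, and deduced that the Clifford torus has least area among closed oriented Lagrangian self-shrinkers.

These rigidity results point to a question that goes back to \cite{CL2} and was the initial motivation for \cite{LY}: is the Clifford torus the only closed embedded Lagrangian self-shrinker in $\C^2$? We show that it is not.

\begin{theorem}\label{thm:main}
There is a smooth closed connected embedded Lagrangian surface $L\subset\C^2$ that satisfies \eqref{eq:shrinker} and has Euler characteristic $-4$. It is nonorientable, passes through the origin, and is invariant under a dihedral subgroup of $SO(4)$ of order $20$.
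\end{theorem}

Apart from the torus, the closed connected surfaces that admit Lagrangian embeddings in $\C^2$ are the nonorientable ones with $\chi=-4k$, $k\ge1$ \cite{Audin,Givental,Nemirovski,Shevchishin}. Thus $L$ has the simplest topology available after the torus. Since $\chi(L)<0$, it has no continuous symmetry. Whether every embedded Lagrangian self-shrinking \emph{torus} is the Clifford torus is not settled here.

The construction gives all of these topological types as immersions.

\begin{theorem}\label{thm:family}
For every $k\ge1$, the closed connected nonorientable surface with $\chi=-4k$ admits a Lagrangian immersion into $\C^2$ satisfying \eqref{eq:shrinker}. Exactly one point is mapped to the origin, so the immersion does not factor through a nontrivial covering.
\end{theorem}

The proof builds the surfaces from a quadrilateral by reflection, as Lawson \cite{Lawson} did for minimal surfaces in $S^3$. The configuration was suggested by the tropical constructions of Mikhalkin \cite{Mikhalkin} and Matessi \cite{Matessi}. Heuristically, $L$ joins a disk to two M\"obius bands of Lee--Wang type, but no gluing is used. The quadrilateral depends on an angle $\vt\in[\pi/5,\pi/4]$. For $\vt=\pi/4$ it is a square on the Clifford torus, and $\vt=\pi/5$ gives $L$. We pass from one value to the other by Leray--Schauder degree, using a spinor form of the Lagrangian condition (compare H\'elein--Romon \cite{HR}). The radial projection of the quadrilateral spans a geodesic hexagon in $S^3$, and Rad\'o's nodal argument \cite{Rado} gives the monotonicity behind embeddedness. The main difficulty is that solutions might escape to infinity along grim reapers. Using the Anciaux profile equation as a barrier, we show that a very large solution would be cut in two by a curve far from the origin. The Gaussian conservation laws on one half are then inconsistent.

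Section~\ref{sec:prelim} sets up the boundary value problem. Section~\ref{sec:hull} establishes the convex hull property and its consequences. Section~\ref{sec:radius} contains the radius estimate, and Section~\ref{sec:existence} the degree argument. The two theorems are proved in Section~\ref{sec:closed}.

\section{Preliminaries and the free boundary problem}\label{sec:prelim}

The letters $c,C$ denote positive constants, which are absolute unless the context shows otherwise.

\subsection{Basic Lagrangian identities}

Write $X=\xi+i\eta$ with $\xi,\eta\in\R^2$, and let $J$ be multiplication by $i$. Put
\[
\omega(Y,Z)=\langle JY,Z\rangle,\quad \Omega(Y,Z)=Y_1Z_2-Y_2Z_1,\quad
\rho=\tfrac12|X|^2,\quad \lambda=\langle JX,dX\rangle=\xi\cdot d\eta-\eta\cdot d\xi .
\]
Let $e(\kappa)=(\cos\kappa,\sin\kappa)$, let $\jj$ be the rotation of $\R^2$ by $\pi/2$, and define $I_\beta Y=\ee^{i\beta}\jj\overline Y$. A map of a planar domain is weakly conformal and Lagrangian, with Lagrangian angle $\beta$, when
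\begin{equation}\label{eq:dirac}
X_t=I_\beta X_s .
\end{equation}
Differentiating gives
\begin{equation}\label{eq:lap}
X_{ss}+X_{tt}=J(\beta_sX_s+\beta_tX_t),
\end{equation}
that is, $H=J\nabla\beta$. Hence \eqref{eq:shrinker} is equivalent to
\begin{equation}\label{eq:phase}
d\beta=\lambda .
\end{equation}
On a solution, $|\nabla\beta|=|H|\le|X|$. Let $\Lc=\Delta-\langle\nabla\rho,\nabla\cdot\rangle$, in the induced metric. For a function $\phi$ on $\C^2$ we have $\Lc\phi=\operatorname{tr}_{T\Sigma}D^2\phi-\langle X,D\phi\rangle$. Therefore
\begin{equation}\label{eq:L}
\Lc\beta=0,\qquad \Lc\rho=2-|X|^2,\qquad \Lc n=-n,\qquad \Lc m=-2m,
\end{equation}
for every real linear function $n$ and every trace-free Hermitian form $m$. The first identity follows from $\dv\lambda=\langle JX,H\rangle=\langle\nabla\rho,\nabla\beta\rangle$.

\subsection{The boundary conditions}

Let $0\le\delta\le\pi/20$, $\vt=\pi/4-\delta$ and $a=4\delta/\pi\le1/5$. Define
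\[
A_+=e(\vt),\qquad A_-=e(\pi-\vt),\qquad B_\pm=e(\tfrac\pi2\pm\vt),\qquad E_\pm=i\,e(\pm\vt),
\]
\[
M_\pm=\operatorname{span}_\R(A_\pm,E_\pm),\qquad P_\pm=\operatorname{span}_\R(B_\pm,E_\pm).
\]
The $M_\pm$ are complex lines with orthogonal complements $\C B_\pm$, and the $P_\pm$ are Lagrangian planes. The antiholomorphic involution
\[
\sigma(\xi_1,\xi_2,\eta_1,\eta_2)=(-\xi_1,\xi_2,\eta_1,-\eta_2)
\]
exchanges the subscripts $\pm$.

Let $Q=[0,1]\times[0,h]$, where $h>0$ is unknown. Put $o_-=(0,0)$ and $o_+=(1,h)$, and let $z^\sigma=o_+-z$ be the point opposite to $z=(s,t)$. We look for a solution of \eqref{eq:dirac} and \eqref{eq:phase} with $X(z^\sigma)=\sigma X(z)$, $\beta(z^\sigma)=\pi-\beta(z)$, and
\begin{equation}\label{eq:bc}
\begin{array}{ll}
X\in M_+\ \text{on the bottom side},& X\in P_-,\ \beta=0\ \text{on the left side},\\
X\in M_-\ \text{on the top side},& X\in P_+,\ \beta=\pi\ \text{on the right side}.
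\end{array}
\end{equation}
By \eqref{eq:dirac}, the conormal along each side is orthogonal to the plane containing that side. On the left side,
\begin{equation}\label{eq:left}
X=\zeta B_-+yE_-,\qquad X_s=\zeta_t\,e(-\vt)+iy_tB_-,\qquad \lambda(\partial_s)=\zeta y_t-y\zeta_t .
\end{equation}
The equations are preserved when $X$ is extended across a side by the orthogonal reflection fixing the corresponding plane. The angle $\beta$ is extended evenly across the horizontal sides, and oddly about its boundary value across the vertical sides.

For $\delta=0$ the problem is solved by the \emph{Clifford square}
\begin{equation}\label{eq:square}
h=1,\qquad \beta=\pi s,\qquad X=\sqrt2\,\ee^{i\pi s/2}\bigl(\cos\tfrac{\pi t}2\,A_++\sin\tfrac{\pi t}2\,E_-\bigr).
\end{equation}
For $\delta>0$ we have $M_\pm\cap P_\mp=\{0\}$, so the corners $o_\pm$ are mapped to the origin.

\subsection{A fixed point formulation}\label{sub:fixed}

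In this subsection $\R^2$ is also regarded as a complex line with imaginary unit $\jj$ and conjugation $u\mapsto u^*$. We write $z=s+\jj t$, $\bar\partial=\frac12(\partial_s+\jj\partial_t)$ and $u^\sigma(z)=u(z^\sigma)$. Given $U:Q\to\R^2$ and $\beta$ with $\beta^\sigma=\pi-\beta$, set
\begin{equation}\label{eq:XU}
X=\ee^{i\beta/2}\bigl(U+i(U^\sigma)^*\bigr).
\end{equation}
Then $X^\sigma=\sigma X$, and \eqref{eq:dirac} is equivalent to
\begin{equation}\label{eq:U}
\bar\partial U=\tfrac12(\bar\partial\beta)(U^\sigma)^* .
\end{equation}
The conditions on $X$ in \eqref{eq:bc} say that $U\in\R e(\vt)$ on the bottom and right sides, $U\in\R e(-\vt)$ on the top side, and $U\in\R B_-$ on the left side.

Let $F$ be the holomorphic function with bounded imaginary part that vanishes at the center of $Q$, with $\Im F=-\delta$ on the bottom and right sides and $\Im F=\delta$ on the other two. Then $F^\sigma=-F$, and $F-a\log z$ is smooth at $o_-$. Write
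\[
U=\ee^FV,\qquad V=|z-o_+|^{2a}W .
\]
The boundary conditions become independent of $\delta$: the function $\ee^{-\jj\pi/4}V$ is imaginary on the top side and real on the other three. Also
\begin{equation}\label{eq:size}
|U|\asymp(|z-o_-|\,|z-o_+|)^a|W|.
\end{equation}

By reflection, $\ee^{-\jj\pi/4}V$ extends to a function with period $2$ in $s$ and antiperiod $2h$ in $t$. On such functions $\bar\partial$ is invertible by Fourier series, and its inverse is convolution with a kernel $K$ that has a simple pole. Thus $\bar\partial V=g$ has a unique solution $V=Tg\in W^{1,p}$ with these boundary conditions, for every $g\in L^p(Q)$, $p>2$. Note that $Tg(o_+)=0$. Put
\[
\mathcal Tg=|z-o_+|^{-2a}\,T\bigl(|z-o_+|^{2a}g\bigr),\qquad
\mathfrak q=\ee^{-2\Re F}\bigl(|z-o_-|/|z-o_+|\bigr)^{2a}.
\]
The function $\mathfrak q$ is continuous and positive, and \eqref{eq:U} becomes
\begin{equation}\label{eq:W}
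W=\mathcal T\bigl(\tfrac12\mathfrak q\,(\bar\partial\beta)(W^\sigma)^*\bigr).
\end{equation}
We identify all the rectangles with the unit square by rescaling $t$.

\begin{lemma}\label{lem:T}
Let $2<p\le4$. Then $\mathcal Tg\in C^0(Q)$ depends continuously on $(g,h,\delta)\in L^p\times(0,\infty)\times[0,\pi/20]$. It stays in a compact set when $\|g\|_p$, $h$ and $1/h$ are bounded, and it vanishes at $o_+$.
\end{lemma}

\begin{proof}
Away from $o_+$ this follows from $W^{1,p}\subset C^{1-2/p}$. Translate $o_+$ to $0$. Since $Tg(0)=0$, we may replace $K(z-w)$ by $K(z-w)-K(-w)$, which is bounded by $C|z|/(|z-w||w|)$. As $a<1/p$, H\"older's inequality gives
\[
|\mathcal Tg(z)|\le C\int\frac{|z|^{1-2a}|g(w)|}{|z-w|\,|w|^{1-2a}}\,dw\le C|z|^{1-2/p}\|g\|_p ,
\]
uniformly in $\delta$.
\end{proof}

Now let $W\in C^0(Q;\R^2)$, $h$ and $\delta$ be arbitrary. Form $U$ and $\rho=\frac12(|U|^2+|U^\sigma|^2)$. Let $\beta$ be the weak solution, in the flat metric of $Q$, of
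\begin{equation}\label{eq:beta}
\dv(\ee^{-\rho}\nabla\beta)=0,\qquad \beta|_{s=0}=0,\quad\beta|_{s=1}=\pi,\quad \beta_t|_{t=0,h}=0 .
\end{equation}
By uniqueness $\beta^\sigma=\pi-\beta$. By reflection and Meyers' theorem \cite{Meyers}, $\beta$ is bounded in $W^{1,p_0}$ for some $p_0>2$, where the exponent and the bound depend only on upper bounds for $\rho$, $h$ and $1/h$. For $p<p_0$, it therefore depends continuously in $W^{1,p}$ on $h$ and on $\rho$, under bounded almost everywhere convergence.

Let $W^+$ be the right side of \eqref{eq:W}, and let $X^+$ be given by \eqref{eq:XU} in terms of $W^+$ and $\beta$. Then $X^+$ is bounded and depends continuously on the data in $W^{1,3/2}$. Define
\[
\Pi=\frac1h\int_Q\langle JX^+,X^+_s\rangle\,ds\,dt,\qquad
\mathcal K_\delta(W,h)=(W^+,\,h+\pi-\Pi).
\]
By Lemma~\ref{lem:T}, $\mathcal K$ is continuous in $(W,h,\delta)$, and it is compact on sets where $\|W\|_\infty$, $h$ and $1/h$ are bounded. From now on a \emph{solution} means a fixed point of $\mathcal K_\delta$, together with the associated $X$ and $\beta$. The Clifford square is a solution.

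\begin{lemma}\label{lem:reg}
Every solution has the following properties.
\begin{enumerate}
\item[\rm(i)] $X$ is a smooth immersion of $Q\setminus\{o_\pm\}$, and of $Q$ if $\delta=0$. It extends smoothly across the sides by reflection, belongs to $C^0\cap W^{1,2}$, and satisfies $d\beta=\lambda\ne0$. In particular $X\neq0$ on $Q\setminus\{o_\pm\}$.
\item[\rm(ii)] $W(o_-)\ne0$. As $z\to o_-$ we have $|X|\asymp|z|^a$ and, for one choice of sign,
\begin{equation}\label{eq:corner}
X/|X|=\pm\,e(\vt+a\arg z)+o(1).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:T} and its proof, $U$ is H\"older continuous on $Q$. Schauder estimates after reflection give $\beta\in C^{1,\alpha}(Q)$, so $V\in W^{1,p}$ for all $p<\infty$. Hence $X\in W^{1,2}$. Iteration gives smoothness away from $o_\pm$, and everywhere if $\delta=0$.

The form $\lambda$ is closed by \eqref{eq:dirac}. By \eqref{eq:lap} and \eqref{eq:beta}, the form $d\beta-\lambda$ is also coclosed. Its tangential part vanishes on the vertical sides, and its normal part on the horizontal sides. It lies in $L^2$, so by reflection it extends to a harmonic form on a torus, and it is a constant multiple of $ds$. The constant is $\pi-\Pi=0$.

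Reflect $\beta$ to the annulus $[0,1]\times\R/2h\mathbb Z$. By the maximum principle, each of the sets $\{\beta<\beta_0\}$ and $\{\beta>\beta_0\}$ is connected. An interior critical point would be a saddle \cite{HW}, and this is impossible in a planar domain. On the vertical sides, including their endpoints, $\beta_s>0$ by Hopf's lemma, which holds for H\"older coefficients \cite{FG}. Thus $\lambda\neq0$, and so $X\ne0$ and $dX\neq0$. This proves (i).

Suppose that $W(o_-)=0$. Then $V$ vanishes at both corners $o_\pm$. Since $V\in W^{1,p}$ for all $p$ and $a\le1/5$, near $o_-$ we get $|X|\le C|z|^{3/4}$ and $dX\in L^4$. But $|X||dX|\ge|d\beta|\ge c$ there, which is a contradiction. So $V(o_-)$ is a nonzero multiple of $e(\pi/4)$. By \eqref{eq:size},
\begin{equation}\label{eq:corner2}
\ee^{-\Re F}X=\ee^{i\beta/2}\bigl(\ee^{\jj\Im F}V+O(|W^\sigma|)\bigr)\quad\text{near }o_- .
\end{equation}
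As $W(o_+)=0$ and $\beta(o_-)=0$, this gives (ii).
\end{proof}

\section{Convex hull and monotonicity}\label{sec:hull}

\subsection{Admissible solutions}

Put $\ell=\xi_2+\eta_1$. A solution is \emph{admissible} if $\ell>0$ on $Q\setminus\{o_\pm\}$. The Clifford square is admissible. Let $\mathcal C$ be the convex cone spanned by $A_\pm$ and $E_\pm$. It is defined by
\[
\xi\cdot B_-\ge0,\qquad\xi\cdot B_+\ge0,\qquad
\alpha_-:=\eta\cdot B_-\ge0,\qquad\alpha_+:=-\eta\cdot B_+\ge0 .
\]
Equivalently, $\arg\xi\in[\vt,\pi-\vt]$ and $\arg\eta\in[-\vt,\vt]$. In particular,
\begin{equation}\label{eq:cone}
\xi_2\ge\tfrac12|\xi|,\qquad\eta_1\ge\tfrac12|\eta|\qquad\text{on }\mathcal C .
\end{equation}
Let $\widehat Q$ be the closed disk obtained from $Q$ by introducing polar coordinates at $o_\pm$.

\begin{lemma}\label{lem:hull}
For an admissible solution, $X/|X|$ extends continuously to $\widehat Q$. On $\partial\widehat Q$ it runs once, monotonically, through the geodesic hexagon
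\begin{equation}\label{eq:hex}
A_+,\ E_+,\ B_+,\ A_-,\ E_-,\ B_- .
\end{equation}
The edges $B_+A_-$ and $B_-A_+$ come from the corners, and reduce to points if $\delta=0$. The interior of $Q$ is mapped into the interior of $\mathcal C$. Admissibility is an open and closed condition on the set of solutions $(W,h,\delta)$.
\end{lemma}

\begin{proof}
The sign in \eqref{eq:corner} is $+$, which gives the extension and the two corner edges. On the bottom side write $X=r\ee^{i\varphi}A_+$. Then
\begin{equation}\label{eq:bottom}
r^2d\varphi=d\beta ,
\end{equation}
so $\varphi$ increases strictly from $0$. The curve stays in the half-plane $\ell>0$ and ends on $M_+\cap P_+=\R E_+$. Hence it ends at $\varphi=\pi/2$. By \eqref{eq:left}, the same argument applies to the left side. The other two sides follow by symmetry.

For every linear function $n$, \eqref{eq:L} gives
\begin{equation}\label{eq:ratio}
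\dv\bigl(\ee^{-\rho}\ell^2\nabla(n/\ell)\bigr)=0,
\end{equation}
and $n/\ell$ is continuous on $\widehat Q$. The hexagon lies in $\mathcal C$ and spans $\R^4$. The strong maximum principle now shows that the four functions defining $\mathcal C$ are positive in the interior.

By \eqref{eq:cone}, admissible solutions satisfy $\ell\ge|X|/2$. This passes to limits, and $X\ne0$ off the corners for every solution. So the condition is closed. It is open by \eqref{eq:corner2} near the corners, and by uniform convergence elsewhere.
\end{proof}

\subsection{Level curves and the left boundary curve}

In the rest of this section and in Section~\ref{sec:radius}, $X$ is admissible and $\delta>0$. Each level set $\{\beta=\beta_0\}$, $0<\beta_0<\pi$, is an arc from the bottom side to the top side. Along these arcs write
\begin{equation}\label{eq:polar}
\eta=y\,e(\kappa),\qquad \xi=x\,e(\kappa)+\zeta\,\jj e(\kappa),\qquad y>0,\quad|\kappa|\le\vt .
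\end{equation}
Then $\zeta>0$ in the interior, $\alpha_\pm=y\sin(\vt\mp\kappa)$, and
\begin{equation}\label{eq:lambdapolar}
\lambda=x\,dy-y\,dx+2y\zeta\,d\kappa .
\end{equation}

\begin{lemma}\label{lem:mono}
Along every such level curve, from bottom to top, $\alpha_-$ is strictly decreasing and $\alpha_+$ is strictly increasing. Hence $\kappa$ decreases strictly from $\vt$ to $-\vt$. Moreover, $X$ is injective on $Q\setminus\{o_\pm\}$.
\end{lemma}

\begin{proof}
Let $e_2$ be the unit tangent of the level curve at an interior point $q$, and put $n=\omega(\cdot,e_2)$. This linear function vanishes on the tangent plane at $q$. It also vanishes at $X(q)$, since $\lambda(e_2)=0$. By \cite{HW}, $q$ is surrounded by at least four sectors on which $n$ alternates in sign.

By \eqref{eq:ratio}, each sector is joined to $\partial\widehat Q$ by an arc on which $n$ keeps its sign, endpoint included. Take four consecutive sectors. Arcs of opposite sign cannot meet. Two arcs of the same sign cannot meet either, since they would enclose one of the other two sectors. So there are four points of the hexagon, in cyclic order, at which $n$ alternates in sign.

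Suppose that $n(B_-)=0$ or $n(B_+)=0$. The points $A_+,B_-,B_+,A_-$ lie in this order on an arc of a great circle of length less than $\pi$. After a change of sign, $n\ge0$ at $B_-,A_+$ and $n\le0$ at $B_+,A_-$. Then $n$ changes sign at most twice around \eqref{eq:hex}, a contradiction. Since $n(B_\pm)=d(\eta\cdot B_\pm)(e_2)$, both $\alpha_\pm$ have nonzero derivative along the level curve. The directions follow because $\alpha_-=0$ on the top side and $\alpha_+=0$ on the bottom side.

Thus $(\kappa,\beta)$ maps the interior of $Q$ diffeomorphically onto $(-\vt,\vt)\times(0,\pi)$. For fixed $\kappa$, \eqref{eq:lambdapolar} shows that $x/y$ is strictly decreasing in $\beta$. So $X$ is injective in the interior. The boundary is mapped injectively into $\partial\mathcal C$ by Lemma~\ref{lem:hull}.
\end{proof}

Let $\Gamma$ be the planar curve $(\zeta,y)$ traced by the left side, as in \eqref{eq:left}. It runs in the first quadrant from $(0,0)$ to a point $(0,\bar y)$, with increasing polar angle.

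\begin{lemma}\label{lem:convex}
The curve $\Gamma$ is the graph of a concave function $\zeta(y)$, $0\le y\le\bar y$.
\end{lemma}

\begin{proof}
Hopf's lemma and \eqref{eq:left} give $y_t=\partial_s\alpha_->0$ on the open left side. Suppose that $d\zeta/dy$ is smaller at $t_1$ than at $t_2$, where $t_1<t_2$. The function $n=\xi\cdot e(-\vt)+\mu\alpha_-$ vanishes on the left side, and $n_s=\zeta_t+\mu y_t$ there. Choose $\mu\in\R$ with $n_s(0,t_1)<0<n_s(0,t_2)$. By \eqref{eq:ratio}, there is an arc in $\{n<0\}$ from $(0,t_1)$ to a boundary point where $n<0$. Similarly there is an arc in $\{n>0\}$ from $(0,t_2)$ to a boundary point where $n>0$.

Now $n(E_-)=n(B_-)=0$, while $n(A_-)<0$, $n(B_+)<0$ and $n(A_+)>0$. Going up the left side and on through $E_-,A_-,B_+,E_+,A_+,B_-$, we therefore meet all negative values before all positive values. So the two arcs cross, which is impossible.
\end{proof}

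\subsection{Area estimates}

Let $R=\max_Q|X|$, and let $b$ be the area between $\Gamma$ and the $y$-axis. By \eqref{eq:left}, $2b=\int_\Gamma|H|$. When we use the divergence theorem, the corners $o_\pm$ make no contribution. Indeed, $X\in W^{1,2}$, so they are surrounded by arcs of arbitrarily small induced length. The identity \eqref{eq:LY} below is a weak form of the level set relation of Lee--Yeon \cite{LY}.

\begin{lemma}\label{lem:area}
We have $c(1+R^2)^{-1}\le b\le R^2$ and $\Area(Q)\le C(1+R^2)^2$.
\end{lemma}

\begin{proof}
The upper bound for $b$ is clear. For a function $k(\beta)$, \eqref{eq:L} gives
\[
\dv(k\nabla\rho-k'\nabla\beta)=2k-(k+k'')|H|^2 .
\]
The normal derivative of $\rho$ vanishes on $\partial Q$, so
\begin{equation}\label{eq:LY}
\int_Q\bigl(2k-(k+k'')|H|^2\bigr)=2b\,(k'(0)-k'(\pi)).
\end{equation}
The choices $k=1$, $\sin\beta$ and $\sin^2\beta$ give
\[
\int|H|^2=2\Area(Q),\qquad\int\sin\beta=2b,\qquad
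2\int|H|^2=\int(2+3|H|^2)\sin^2\beta .
\]
Hence $\Area(Q)\le(1+\frac32R^2)b$.

Next apply Stokes' theorem to $(\xi\cdot B_-)\,d\alpha_-$. The top and left sides contribute nothing. By \eqref{eq:bottom}, the bottom side contributes $\frac\pi2\sin^22\vt$. The right side contributes at most $b/2$ in absolute value. So $\Area(Q)+b/2\ge c$, and the lemma follows.
\end{proof}

\section{The radius estimate}\label{sec:radius}

\begin{proposition}\label{prop:radius}
There is a constant $R_0$ such that every admissible solution with $0<\delta\le\pi/20$ satisfies $|X|\le R_0$.
\end{proposition}

We argue along a sequence of admissible solutions with $R\to\infty$. Put $\Lambda=\log R$. We write $u\prec v$ if $|u|\le C\Lambda^Cv$, and call a quantity \emph{negligible} if it is $O(R^{-N})$ for every $N$. Let $\gamma$ be the level curve $\{\beta=\pi/2\}$. It passes through the center of $Q$.

\subsection{Far points}

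A radial function of $\beta$ alone satisfies the Anciaux equation $\rho''=-(1-1/\rho)(1+\rho'^2)$. The factor $1-1/\rho$ makes a large maximum persist over a range of angles slightly longer than $\pi/2$. The next lemma uses this small margin.

\begin{lemma}\label{lem:far}
There are points $q_0$ on the left side and $q_*\in\gamma$, joined by a path on which $|X|\ge R/3$, with the following properties. If $X(q_0)=X_0=\zeta_0B_-+y_0E_-$ and $X(q_*)=X_*=\xi_*+i\eta_*$, then
\begin{equation}\label{eq:far}
|X_0|\ge R-1,\qquad |X_*-X_0|\prec1,\qquad \xi_*\cdot\eta_*\prec1+y_0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $f(\beta)$ satisfy $f''=-(1-R^{-2})(1+f'^2)$. Suppose that, at a point with $|X|\ge R/2$, a function $\Psi$ satisfies
\begin{equation}\label{eq:Psi}
\begin{gathered}
d\Psi=\langle N,dX\rangle,\qquad N=X-\bigl(f'+o(R^{-2})\bigr)JX+N',\\
\Lc\Psi=2-|X|^2-f''|H|^2+o(1),
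\end{gathered}
\end{equation}
where $N'\perp X,JX$ and $|N'|=o(1)$. We claim that $\Psi$ has no interior local maximum at this point. If $d\Psi=0$, then $N$ is normal and $JN$ is tangent. Hence
\[
|H|^2\ge\frac{\lambda(JN)^2}{|N|^2}=\frac{|X|^4}{|N|^2}\ge\frac{(1-o(R^{-2}))|X|^2}{1+f'^2}.
\]
Therefore $\Lc\Psi\ge2-|X|^2/R^2-o(1)>0$, which proves the claim. It also applies on a horizontal side if $\Psi$ is even under the reflection across that side.

\smallskip
\emph{Step 2.} By symmetry, $\rho$ attains its maximum at a point where $\beta=\beta_1\le\pi/2$. Suppose that $\beta_1>0$. On $[0,\beta_1]$ take
\[
f'=\tan\bigl(R^{-2}+(1-R^{-2})(\beta_1-\beta)\bigr).
\]
The oscillation of $f$ is at most $C\Lambda$. Consider the maximum of $\rho-f(\beta)$ on $\{\beta\le\beta_1\}$. It is not attained where $\beta=\beta_1$: at the maximum point of $\rho$ we have $\nabla\rho=0$ and $f'>0$, so the function increases in the direction $-\nabla\beta$. By Step~1, it is attained on the left side. So in all cases there is a point $q_0$ on the left side with $\rho(q_0)\ge R^2/2-C\Lambda$.

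\smallskip
\emph{Step 3.} If $X_0$ is within distance $\Lambda^{5/2}$ of one of the lines $M_\pm$, let $X_1$ be its orthogonal projection onto that line. Otherwise let $X_1=X_0$. Write
\[
X=wX_1/|X_1|+X^\flat,\qquad w\in\C,\quad X^\flat\perp X_1,JX_1 .
\]
Let $\mathcal O$ be the component of $\{\beta\le\pi/2,\ |X-X_1|<R/2\}$ containing $q_0$. On its closure define
\[
\mu=R^2|X^\flat|^2/|w|^2,\qquad\tau=R^2\arg w-\beta,\qquad
\Psi=\rho-f(\beta)-\Lambda^{-3}\mu-\Lambda^{-9}\tau^2,
\]
where now $f(0)=0$ and $f'=-\tan(R^{-2}+(1-R^{-2})\beta)$. Thus $-C\Lambda\le f\le0$ on $[0,\pi/2]$.

Let $q_*$ be a maximum point of $\Psi$. At $q_0$ we have $\tau=0$ and $\mu\le2\Lambda^5$. Comparing the two values shows that, at $q_*$,
\begin{equation}\label{eq:loc}
R^2-|X|^2\le C\Lambda^2,\qquad|X^\flat|\le C\Lambda^{5/2},\qquad|\tau|\le C\Lambda^{11/2}.
\end{equation}
In particular $|X_*-X_1|\le|X^\flat|+o(1)$, so $q_*\in\mathcal O$. If $X_0$ is farther than $\Lambda^{5/2}$ from both lines, then $\mu(q_0)=0$ and the comparison gives $|X^\flat|\le C\Lambda^2$. In that case $q_*$ is not on a horizontal side. In the other case $q_*$ can only lie on the horizontal side whose line contains $X_1$, and $\Psi$ is even across it.

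We check \eqref{eq:Psi} at $q_*$. The function $\mu$ is invariant under complex scalings of $X$. So $D\mu\perp X,JX$, $|D\mu|\le C\Lambda^{5/2}$ and $\Lc\mu=O(1)$. Next, $d\tau=\langle Z,dX\rangle$ with
\[
Z=\bigl(R^2/|w|^2-1\bigr)J(X-X^\flat)-JX^\flat .
\]
Here $\langle Z,X\rangle=0$, $\langle Z,JX\rangle=R^2-|X|^2$ and $|Z|\le C\Lambda^{5/2}$. Also $\Lc\tau=R^2\Lc(\arg w)=O(1)$. By \eqref{eq:loc}, the error in the coefficient of $JX$ is $O(\Lambda^{-3/2}R^{-2})$, $|N'|=O(\Lambda^{-1/2})$, and the error in $\Lc\Psi$ is $O(\Lambda^{-3})$. So Step~1 excludes $0<\beta(q_*)<\pi/2$.

Suppose that $\beta(q_*)=0$. The derivative of $\Psi$ along the left side vanishes, and the conormal is orthogonal to $X$. Hence $|X^\top|\le|N'|=o(1)$. Since $\nabla\beta=JX-JX^\top$,
\[
\langle\nabla\Psi,\nabla\beta\rangle=\bigl(R^{-2}+o(R^{-2})\bigr)|H|^2-\langle N',JX^\top\rangle=1+o(1).
\]
This is impossible at a maximum. Thus $q_*\in\gamma$.

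\smallskip
\emph{Step 4.} The first two estimates in \eqref{eq:far} are now clear. Since $\arg w\prec R^{-2}$ at $q_*$, we have $\omega(X_1,X_*)\prec1$. Also $\omega(X_0-X_1,X_*)=\omega(X_0^\flat,X_*^\flat)\prec1$. Write $X_0=\xi_0+i\eta_0$ and $X_*-X_0=\xi'+i\eta'$. As $\xi_0\cdot\eta_0=0$,
\[
\xi_*\cdot\eta_*=\omega(X_0,X_*)+2\eta_0\cdot\xi'+\xi'\cdot\eta'\prec1+y_0 .\qedhere
\]
\end{proof}

\subsection{The middle level curve}

Near $\gamma$ the tangent planes are far from both $\R^2$ and $i\R^2$. Since the surface stays in $\mathcal C$, it can only approach one of these planes where $|X|$ is large.

\begin{lemma}\label{lem:mid}
There is $c_*\in(0,1)$ such that
\[
\min(|\xi|,|\eta|)\ge\frac{c_*|X|}{1+|X|^2}
\]
at every point of $\gamma$ where $\operatorname{dist}(X,M_+\cup M_-)\ge|X|/10$.
\end{lemma}

\begin{proof}
Let $q$ be such a point. Put $r=|X(q)|$ and $\mu=c_1r/(1+r^2)$, with $c_1$ small. We may assume that $|\xi(q)|<\mu$. The set
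\[
\mathcal O=\{|X-X(q)|<r/20,\ |\beta-\pi/2|<\pi/4,\ |\xi|<\mu\}
\]
has compact closure in the interior of $Q$. A Lagrangian plane of angle $\beta$ has an orthonormal basis $\ee^{i\theta_1}v_1,\ee^{i\theta_2}v_2$, with $v_1,v_2$ real and $\theta_1+\theta_2=\beta$ modulo $\pi$. Hence $|\nabla\xi|^2$ and $|\nabla\eta|^2$ are both at least $1-|\cos\beta|$. So on $\mathcal O$ we have $\Lc|\xi|^2=2|\nabla\xi|^2-2|\xi|^2\ge1/4$. Put
\[
\Psi=\xi_2-\frac{|\xi|^2}{4\mu}+\mu\Bigl(\frac{|X-X(q)|^2}{r^2}+\bigl(\beta-\tfrac\pi2\bigr)^2\Bigr).
\]
For small $c_1$,
\[
\Lc\Psi\le-\frac1{16\mu}+C\mu(r^{-2}+r^2)<0 .
\]
By \eqref{eq:cone}, $\Psi\ge\mu/400$ on $\partial\mathcal O$. Therefore $\xi_2(q)\ge\Psi(q)\ge\mu/400$. The argument for $\eta$ is the same, with $\eta_1$ in place of $\xi_2$.
\end{proof}

We parametrize $\gamma$ by $\kappa$ and put $g=x/(2y)$, in the notation of \eqref{eq:polar}. Since $\lambda=0$ along $\gamma$, \eqref{eq:lambdapolar} gives $g'=\zeta/y\ge0$. The center of $Q$ is fixed by $\sigma$, so it has $\kappa=0$ and $g=0$. We have
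\[
X=y\bigl((2g+i)e(\kappa)+g'\jj e(\kappa)\bigr),\qquad
\frac{\xi\cdot\eta}{|X|^2}=\frac{2g}{1+4g^2+g'^2}.
\]
Let $e_1=\nabla\beta/|H|$, and let $e_2$ be the unit tangent of $\gamma$ pointing to the top side. Then $\Omega(X,e_2)=\ee^{i\beta}(\langle X,e_1\rangle-i|H|)$ has positive real part. As $\kappa$ decreases along $e_2$,
\begin{equation}\label{eq:sign}
0>\Re\Omega(X,X_\kappa)=|\xi|^2(\arg\xi)'-y^2=y^2\bigl(4g^2+2gg''-1-g'^2\bigr).
\end{equation}
Consequently
\begin{equation}\label{eq:pmono}
\frac d{d\kappa}\,\frac{\xi\cdot\eta}{|X|^2}=\frac{2g'(1+g'^2-4g^2-2gg'')}{(1+4g^2+g'^2)^2}\ge0 .
\end{equation}

\begin{lemma}\label{lem:arc}
On the arc of $\gamma$ between $q_*$ and the center of $Q$, we have $|X|\ge R^{1/3}$.
\end{lemma}

\begin{proof}
A subscript $*$ denotes values at $q_*$. Put $\varepsilon=|\xi_*\cdot\eta_*|/|X_*|^2$, so that $\varepsilon\prec R^{-1}$. By \eqref{eq:pmono}, on the arc in question,
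\begin{equation}\label{eq:squeeze}
|\xi\cdot\eta|\le\varepsilon|X|^2,\qquad\text{that is,}\qquad 2|g|\le\varepsilon(1+4g^2+g'^2).
\end{equation}

\emph{Case 1: $\kappa_*\le0$.} We claim that
\begin{equation}\label{eq:case1}
\kappa_*=-\vt+o(1),\qquad \frac{\xi_*\cdot\eta_*}{|X_*|\,y_*}\prec R^{-1}.
\end{equation}
If $y_0\ge R^{1/2}$, this follows directly from \eqref{eq:far}. Otherwise $|\xi_*/|\xi_*|-B_-|\prec R^{-1}$, and so
\[
\frac{\xi_*\cdot\eta_*}{|\xi_*|\,y_*}-\sin(\kappa_*+\vt)\prec R^{-1}.
\]
The first term is nonpositive, since $g_*\le0$, and the sine is nonnegative. So \eqref{eq:case1} holds again.

By \eqref{eq:case1}, $\varepsilon|g_*|\prec R^{-2}$. As $|g|\le|g_*|$ on the arc, \eqref{eq:squeeze} gives $|g|\le\varepsilon(1+g'^2)$. Wherever $|g|\ge2\varepsilon$, the derivative of $\sqrt{|g|}$ therefore has modulus at least $(8\varepsilon)^{-1/2}$. This can only happen on an interval of length at most $\sqrt{8\varepsilon|g_*|}=o(1)$ starting at $\kappa_*$. Hence $|g|\le2\varepsilon$ on $[-\vt/2,0]$.

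At some point of this interval $g'\le C\varepsilon$, and so $|\xi|\le C\varepsilon y$. Lemma~\ref{lem:mid} applies there and gives $y^2\ge c/\varepsilon$. Both $\alpha_\pm$ are at least $cy$ at this point. By Lemma~\ref{lem:mono}, $y\ge c\varepsilon^{-1/2}\ge R^{1/3}$ on all of $\gamma$.

\smallskip
\emph{Case 2: $\kappa_*>0$.} Now $y_*\le C\alpha_-(q_*)\prec1$ by \eqref{eq:far}, since $\alpha_-$ vanishes at $X_0$. So $y_0\prec1$, $\xi_*\cdot\eta_*\prec1$ and $\varepsilon\prec R^{-2}$. The direction of $\xi_*$ is close to $B_-$, so $\xi_*\cdot\eta_*\ge cRy_*$. With the monotonicity of $\alpha_-$, this gives
\begin{equation}\label{eq:ysmall}
y\prec R^{-1}\qquad\text{on }[0,\kappa_*].
\end{equation}

Lemma~\ref{lem:mid} applies at the center, and at every point where $\kappa$ and $\arg\xi-\pi/2$ are small. Suppose first that $|X|\le1$ at the center. Then $c_*/2\le g'(0)\le2/c_*$. Let $[0,\kappa_1]\subset[0,\kappa_*]$ be the largest interval on which $c_*/4\le g'\le4/c_*$. On it, \eqref{eq:squeeze} gives $g\le C\varepsilon$ and hence $\kappa\le C\varepsilon$, while \eqref{eq:ysmall} gives $|X|\le Cy\le1$. By Lemma~\ref{lem:mid}, the ratio $|\xi|/y=g'+o(1)$ lies in $[c_*/2,2/c_*]$. By continuity $\kappa_1=\kappa_*$, which is absurd because $|X_*|>1$.

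So $|X|>1$ at the center. By Lemma~\ref{lem:mid} and \eqref{eq:ysmall}, we have $|X|\ge R^{1/2}$ and $y\ge c/R$ there. The monotonicity of $\alpha_-$ gives $y\ge c/R$ on all of $[0,\kappa_*]$.

Suppose that $|X|=R^{1/3}$ somewhere on the arc, and take the first such point after the center. By \eqref{eq:sign} and \eqref{eq:ysmall}, $\arg\xi\le\pi/2+o(1)$ at this point. If $\arg\xi\ge\pi/2-\vt/2$, then Lemma~\ref{lem:mid} gives $y\ge cR^{-1/3}$, contrary to \eqref{eq:ysmall}. Otherwise $\xi\cdot\eta\ge c|\xi|y$, because $\kappa\ge0$. Then \eqref{eq:squeeze} gives $y\le C\varepsilon R^{1/3}\prec R^{-5/3}$, contrary to $y\ge c/R$.
\end{proof}

\subsection{Conservation laws}

\begin{proof}[Proof of Proposition~\ref{prop:radius}]
By Lemmas~\ref{lem:far} and~\ref{lem:arc} and by symmetry, $q_0$ is joined to $q_0^\sigma$ by a path on which $|X|\ge R^{1/3}$. Let $S$ be the arc of $\partial Q$ from $q_0$ to $q_0^\sigma$ that contains the bottom side. Let $D$ be the union of the components of $\{|X|<R^{1/3}\}$ that meet $S$. Then $D$ does not meet the rest of $\partial Q$. Put
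\[
\psi=\min(1,R^{1/3}-|X|)\ \text{ on }D,\qquad \psi=0\ \text{ elsewhere}.
\]
Let $\nu$ be the inward unit conormal. If $\dv(\ee^{-\rho}Y)=0$ and $|Y|\le C|X|$, then the divergence theorem and the area bound in Lemma~\ref{lem:area} show that
\begin{equation}\label{eq:flux}
\int_S\psi\,\ee^{-\rho}\langle Y,\nu\rangle\quad\text{is negligible}.
\end{equation}
By \eqref{eq:L}, we may take $Y=\nabla\beta$, or $Y=n_1\nabla n_2-n_2\nabla n_1$ with $n_1,n_2$ linear.

Divide $\Gamma$ at $X_0$ into an initial arc $\Gamma_1$ and a final arc $\Gamma_2$. The left part of $S$ traces $\Gamma_1$, and the right part traces the $\sigma$-image of $\Gamma_2$. By Lemma~\ref{lem:convex}, $\Gamma$ has length at most $Cr$ in every ball of radius $r$. So on these two parts $\psi$ may be replaced by $1$. Put
\[
\Phi_j=\int_{\Gamma_j}\ee^{-\rho}(\zeta\,dy-y\,d\zeta)\ge0 .
\]
The choice $Y=\nabla\beta$ in \eqref{eq:flux} shows that
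\begin{equation}\label{eq:flux1}
\Phi_1-\Phi_2\quad\text{is negligible}.
\end{equation}
After passing to a subsequence, either $\bar y$ is bounded or $\bar y\to\infty$.

\smallskip
\emph{Case 1: $\bar y$ is bounded.} Then $\zeta_0\ge R/2$. The polar angle increases along $\Gamma_1$ up to a value at most $2\bar y/R$. Since $\ee^{-\rho}|X|^2\le1$, we get $\Phi_1\le2\bar y/R$. By concavity, the part of $\Gamma_2$ with $\zeta\le1$ subtends a sector of area at least $\bar y/2$. So $\Phi_2\ge c\bar y$, where $c$ depends on the bound for $\bar y$. Finally $\bar y\ge b/R\ge cR^{-3}$ by Lemma~\ref{lem:area}. These three estimates contradict \eqref{eq:flux1}.

\smallskip
\emph{Case 2: $\bar y\to\infty$.} By concavity, $|X|\ge\bar y/2$ on $\Gamma_2$. Hence the right part of $S$ contributes $O(\ee^{-\bar y^2/16})$ to \eqref{eq:flux}. We claim that
\begin{equation}\label{eq:flat}
y\to0\quad\text{uniformly on }\Gamma_1\cap\{|X|\le r\},\ \text{for each fixed }r .
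\end{equation}
If $\bar y\le R^{1/2}$, this holds because $y/\zeta\le y_0/\zeta_0\le2R^{-1/2}$ on $\Gamma_1$.

If $\bar y>R^{1/2}$, then the contribution of the right part is negligible, and so is $\Phi_1$ by \eqref{eq:flux1}. Take $n_1=\xi\cdot B_+$ and $n_2=\alpha_+$. Both vanish on the bottom side. By \eqref{eq:left}, the flux density $n_1\partial_sn_2-n_2\partial_sn_1$ on the left side is
\[
-\cos^22\vt\;\zeta y_t+\sin^22\vt\;y\zeta_t=\cos4\delta\;\zeta y_t-\sin^22\vt\,(\zeta y_t-y\zeta_t).
\]
Since $\cos4\delta\ge\cos(\pi/5)$, it follows that $\int_{\Gamma_1}\ee^{-\rho}\zeta\,dy$ is negligible. For $y\le\bar y/2$, concavity and Lemma~\ref{lem:area} give
\[
\zeta(y)\ge y\,b/\bar y^2\ge cR^{-4}y,\qquad \zeta(y_1)\le2\zeta(y)\quad\text{for }y_1\le y .
\]
So if a point of $\Gamma_1$ has $|X|\le r$, the arc leading to it lies in $\{|X|\le3r\}$, and $\int y\,dy$ over that arc is negligible. This proves \eqref{eq:flat}.

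Now apply \eqref{eq:flux} with $n_1=\eta_1$ and $n_2=\xi\cdot B_++\alpha_+$. On the bottom side $n_2=0$ and $\nu\in\C B_+$. The numbers $\partial_\nu(\xi\cdot B_+)$ and $\partial_\nu\alpha_+$ are nonnegative by Lemma~\ref{lem:hull}, and their squares add up to $1$. Hence $\partial_\nu n_2\ge1$. Using \eqref{eq:left} and then \eqref{eq:flat}, we obtain
\begin{equation}\label{eq:final}
\int_{\rm bottom}\psi\,\ee^{-\rho}\eta_1\le C\int_{\Gamma_1}\ee^{-\rho}\bigl(y\,|d\zeta|+(y+\zeta)\,dy\bigr)+o(1)=o(1).
\end{equation}

On the other hand, the bottom curve $r\ee^{i\varphi}A_+$ starts at the origin and ends at $r=\bar y$, $\varphi=\pi/2$. By \eqref{eq:bottom}, $\int r^2d\varphi=\pi$. So $\varphi\ge\pi/4$ after the last crossing of $r=2$. On the following arc from $r=2$ to $r=3$, we have $\eta_1\ge1$ and $\psi=1$. Thus the left side of \eqref{eq:final} is at least $\ee^{-9/2}$, a contradiction.
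\end{proof}

\section{Existence of the quadrilaterals}\label{sec:existence}

\subsection{The Clifford square}

\begin{lemma}\label{lem:unique}
For $\delta=0$, the Clifford square is the only admissible solution.
\end{lemma}

\begin{proof}
Use the unitary coordinates $X=z_1A_++z_2E_-$. By Lemma~\ref{lem:hull}, both $z_j$ lie in the first quadrant. So $\Re(z_1\bar z_2)$ is positive in the interior, and also on the open left side. By \eqref{eq:L} it solves $\Lc m=-2m$, so the first Dirichlet eigenvalue of $-\Lc$ on $Q$ is greater than $2$. The function $\Im(z_1\bar z_2)$ solves the same equation and vanishes on $\partial Q$. Hence it vanishes identically, and
\[
(z_1,z_2)=r\ee^{i\varphi}(\cos\tau,\sin\tau).
\]
Since $d\beta=r^2d\varphi$, both $\varphi$ and $\rho$ are functions of $\beta$. Then $2\rho=(1+\rho'^2)|H|^2$, and \eqref{eq:L} gives
\[
\rho''=(1/\rho-1)(1+\rho'^2),\qquad\rho'(0)=\rho'(\pi/2)=0 .
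\]
The function $u=\rho/\sqrt{1+\rho'^2}$ satisfies $u'=u\rho'$ and $u''+u=\sqrt{1+\rho'^2}\ge1$.

Suppose that $\rho$ is not constant. Its minimum on $[0,\pi/2]$ is then less than $1$, and is attained at a critical point $\beta_1$. Choose $\beta_2\in\{0,\pi/2\}$ with $\beta_2\ne\beta_1$. Integrating $(u''+u)\cos(\beta-\beta_2)$ between $\beta_1$ and $\beta_2$ gives
\[
u(\beta_1)\sin|\beta_2-\beta_1|\ge\sin|\beta_2-\beta_1| .
\]
Thus $\rho(\beta_1)=u(\beta_1)\ge1$, a contradiction. Hence $\rho\equiv1$ and $\varphi=\beta/2$. So $X$ is a conformal diffeomorphism onto the square \eqref{eq:square} that respects the corners, and it coincides with \eqref{eq:square}.
\end{proof}

\begin{lemma}\label{lem:nondeg}
The Clifford square is a nondegenerate fixed point of $\mathcal K_0$.
\end{lemma}

\begin{proof}
The solution of \eqref{eq:beta} depends smoothly on $(\rho,h)\in L^\infty\times\R$ as an element of $W^{1,p}$. So $\mathcal K_0$ is $C^1$ near this point. Let $(\dot W,\dot h)$ be fixed by its derivative, and let $\dot X,\dot\beta$ be the corresponding variations. They are smooth by reflection. The argument that gave \eqref{eq:phase} in Lemma~\ref{lem:reg}, applied to the linearized equations, gives
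\[
d\dot\beta=\dot\lambda=2\omega(\dot X,dX)+d\langle JX,\dot X\rangle .
\]
Hence $\dot X^\perp=J\nabla f$, where $2f=\langle JX,\dot X\rangle-\dot\beta$. The variation of the Lagrangian angle is $\dot\beta=\Delta f+d\beta(\dot X^\top)$. Since $X^\top=0$, we also have $\langle JX,\dot X\rangle=d\beta(\dot X^\top)$. Therefore $\Delta f=-2f$.

By \eqref{eq:bc}, $f$ vanishes on the vertical sides and $f_t$ vanishes on the horizontal sides. Moreover $f^\sigma=-f$. The eigenfunctions with these boundary conditions are $\sin(j\pi s)\cos(k\pi t)$, with eigenvalues $2(j^2+k^2)$, where $j\ge1$ and $k\ge0$. The eigenvalue $2$ belongs only to $\sin\pi s$, which is even under $z\mapsto z^\sigma$. So $f=0$.

Thus $\dot X=dX(v)$ for a vector field $v$ that is tangent to the sides of the unit square. The linearized conformality relations are $\partial_sv_2+\partial_tv_1=0$ and $\partial_tv_2-\partial_sv_1=\dot h$. Integrating the second gives $\dot h=0$. Then $v$ is holomorphic and tangent to the sides, so $v=0$. Hence $\dot X=0$, $\dot\beta=0$ and $\dot W=0$.
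\end{proof}

\subsection{Continuation}

\begin{proposition}\label{prop:exist}
For every $\vt\in[\pi/5,\pi/4]$ there is an admissible solution.
\end{proposition}

\begin{proof}
We first show that the set $\mathcal A$ of admissible triples $(W,h,\delta)$ is compact. By Lemma~\ref{lem:unique}, it is enough to find bounds for $\delta>0$. By Proposition~\ref{prop:radius} and Lemma~\ref{lem:area}, we have $\rho\le C$ and $c\le b\le C$. By \eqref{eq:beta},
\[
\int_Q\ee^{-\rho}|\nabla\beta|^2=\pi\int_\Gamma\ee^{-\rho}|H| .
\]
The right side is comparable to $b$. By the Dirichlet principle, the left side is comparable to $h$. So $c\le h\le C$, and $\beta$ is bounded in $W^{1,p_0}$ for a fixed $p_0>2$.

Choose $p\le4$ with $2<p<p_0$, and put $1/p_1=1/p-1/p_0$. By \eqref{eq:W} and Lemma~\ref{lem:T}, $\|W\|_\infty\le C\|W\|_{p_1}$. By \eqref{eq:size}, $|W|\le Cd^{-1/5}$ outside the disks of radius $d$ about $o_\pm$. Hence
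\[
\|W\|_\infty\le Cd^{-1/5}+Cd^{2/p_1}\|W\|_\infty ,
\]
and a small fixed $d$ bounds $\|W\|_\infty$. Since $\mathcal K$ is compact and $\mathcal A$ is closed, $\mathcal A$ is compact.

By Lemma~\ref{lem:hull}, $\mathcal A$ is open in the set of all solutions. So it has a bounded open neighborhood $\mathcal U$ in $C^0\times(0,\infty)\times[0,\pi/20]$ whose closure contains no other solution, and on which $h$ is bounded away from $0$. By general homotopy invariance, the Leray--Schauder degree of $\mathrm{Id}-\mathcal K_\delta$ on the slice $\mathcal U_\delta$ is independent of $\delta$ (see \cite{Deimling}). By Lemmas~\ref{lem:unique} and~\ref{lem:nondeg}, it equals $\pm1$ at $\delta=0$. Hence every slice contains a point of $\mathcal A$.
\end{proof}

\section{Closed surfaces and embeddedness}\label{sec:closed}

\subsection{Reflection}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $N=4k+1$ and $\vt=k\pi/N\in[\pi/5,\pi/4)$, so that $a=1/N$. Let $X$ be given by Proposition~\ref{prop:exist}. Denote by $R_\pm$ and $\sigma_\pm$ the orthogonal reflections fixing $M_\pm$ and $P_\pm$. They preserve \eqref{eq:shrinker} and the Lagrangian condition.

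The map $\varrho=\sigma_-R_+$ rotates $\xi$ by $\pi-4\vt=\pi/N$, and rotates $\eta$ by $-4\vt=\pi/N-\pi$. So $G=\langle R_+,\sigma_-\rangle$ is dihedral of order $4N$. The element $\varrho^{2k+1}R_+$ reflects $\xi$ across the line of angle $\vt+(2k+1)\pi/(2N)=\pi/2$. It reflects $\eta$ across the line of angle $\vt-2(2k+1)\vt=-k\pi$. Thus
\begin{equation}\label{eq:sigma}
\sigma=\varrho^{2k+1}R_+\in G .
\end{equation}
It follows that $G$ also contains $R_-=\sigma R_+\sigma$ and $\sigma_+=\sigma\sigma_-\sigma$.

Let $\Sigma$ be the quotient of $G\times Q$ by the following identifications. For all $z$ we identify $(g\sigma,z)$ with $(g,z^\sigma)$. For $z$ on a side with reflection $g_0$, we identify $(gg_0,z)$ with $(g,z)$. The map $(g,z)\mapsto gX(z)$ descends to $\Sigma$.

The surface $\Sigma$ is closed and connected, with $2N$ faces and $4N$ edges. The corners $(0,h)$ and $(1,0)$ give $N$ vertices, each with four right angles. The corners $o_\pm$ give a single vertex $o$ with $4N$ right angles. Hence
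\[
\chi(\Sigma)=(N+1)-4N+2N=-4k .
\]
An orientation of $\Sigma$ would define a character of $G$ that is $-1$ on $R_+$ and $\sigma_-$ and is $1$ on $\sigma$. This contradicts \eqref{eq:sigma}, so $\Sigma$ is nonorientable.

By Lemma~\ref{lem:reg}, the map is a smooth Lagrangian self-shrinking immersion of $\Sigma\setminus\{o\}$ that avoids the origin. Near $o$ we use the conformal coordinate $u=z^{1/N}$. The map is continuous and belongs to $W^{1,2}$. For $u\ne0$ it satisfies
\[
\Delta X=-\tfrac12|dX|^2X^\perp
\]
in the flat metric. A point has zero capacity, so the equation holds weakly across $u=0$. Continuous $W^{1,2}$ solutions of $|\Delta X|\le C|dX|^2$ are $C^{1,\alpha}$ (see \cite{Giaquinta}). Since $|X|\asymp|u|$ by Lemma~\ref{lem:reg}, we have $dX(o)\neq0$. By conformality $X$ is an immersion at $o$. It is then smooth by Schauder estimates, and it is Lagrangian and satisfies \eqref{eq:shrinker} at $o$ by continuity.
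\end{proof}

\subsection{Embeddedness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=1$ in the preceding proof, so that $\vt=\pi/5$ and $|G|=20$. It remains to show that the immersion of $\Sigma$ is injective. Only $o$ is mapped to the origin.

The cone $\mathcal C$ is the product of a sector of opening $3\pi/5$ in the $\xi$-plane and a sector of opening $2\pi/5$ in the $\eta$-plane. It is preserved by $\sigma$, so its images under $G$ are the cones $\varrho^j\mathcal C$, $0\le j\le9$. Their $\eta$-sectors are the five sectors of a tiling of the plane, each occurring twice. Two cones with the same $\eta$-sector have opposite $\xi$-sectors, which meet only at $0$. Hence no cone meets the interior of another. By Lemmas~\ref{lem:hull} and~\ref{lem:mono}, a point in the interior of a face has the same image as no other point of $\Sigma$.

Now suppose that $gX(z)=X(z_1)$ with $z,z_1\in\partial Q\setminus\{o_\pm\}$. Every element of $G$ has the form $(\xi,\eta)\mapsto(\pm g_1\xi,g_1\eta)$ with $g_1\in O(2)$. So it preserves $|\xi|$, $|\eta|$ and $|\xi\cdot\eta|$. On the open horizontal sides, $\xi$ and $\eta$ are nonzero and parallel. On the open vertical sides, they are nonzero and orthogonal. At the corners $(0,h)$ and $(1,0)$, we have $\xi=0$. On each side, $|\xi|/|\eta|$ is strictly monotone by Lemma~\ref{lem:hull}. Therefore $z_1\in\{z,z^\sigma\}$. After replacing $g$ by $\sigma g$ if necessary, we may assume that $z_1=z$.

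Then $g$ fixes $\eta(z)$, which is a positive multiple of $e(\pm\vt)$. The subgroup of $G$ fixing this vector is $\{1,R_\pm,\sigma_\pm,R_\pm\sigma_\pm\}$. Its elements that also fix $\xi(z)$ are exactly those generated by the reflections of the sides through $z$. So $(g,z)$ and $(1,z)$ are the same point of $\Sigma$. The immersion is therefore injective, and its image is the required surface $L$.
\end{proof}

\end{document}
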